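\documentclass[12pt]{amsart}
\usepackage[margin=2cm,a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A nearly polynomial chromatic bound for graphs with no long induced path}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $t$, and let $G$ be a graph with clique number $\omega$ and no induced path on $t$ vertices. Oum (2026) bounded $\chi(G)$ by $3(t-3)^{\omega+4}$, and Zhou, Huang, and Zhou (2026) lowered the bound to $2^{O(\log^2\omega)}$. We prove that
\[
\chi(G)\le 2^{(\log\omega)^{1+o(1)}}.
\]
We also prove that $\chi(G)$ is at most a fixed power of the fractional chromatic number of $G$. This reduces the polynomial $\chi$-boundedness of these graphs to its fractional version.
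\end{abstract}
\maketitle

\section{Introduction}
Graphs in this paper are finite and simple, and logarithms have base two. A graph is \emph{$P_t$-free} if it contains no induced copy of the $t$-vertex path $P_t$. The chromatic number and clique number of $G$ are $\chi(G)$ and $\omega(G)$. The \emph{fractional chromatic number} $\chi_f(G)$ is the least total weight of a weighting of the stable sets that covers every vertex with weight at least one. Equivalently, it is the least $k$ such that, under every nonnegative weighting of the vertices, some stable set carries a fraction $1/k$ of the weight. We apply these parameters to vertex sets through the subgraphs they induce. We use $N(\cdot)$ and $N[\cdot]$ for open and closed neighborhoods. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them. A $P_j$ \emph{from $v$ into $X$} is an induced $j$-vertex path that starts at $v$ and has its other vertices in $X$. We fix $t\ge5$, and all constants may depend on $t$.

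For $P_t$-free graphs with clique number $\omega$, Gy\'arf\'as~\cite{Gy} obtained $\chi\le(t-1)^{\omega-1}$. The base was lowered to $t-2$ by Gravier, Ho\`ang, and Maffray~\cite{GHM}, and to $t-3$, up to a constant factor, by Oum~\cite{Oum}. Bounds of the form $\omega^{O(\log\omega)}$ were found for $t=5$ by Scott, Seymour, and Spirkl~\cite{SSS}, for $t=6$ by Huang, Zhou, and Zhou~\cite{HZZ6}, and for every $t$ by Zhou, Huang, and Zhou~\cite{ZHZ}. Polynomial bounds are known for $t=5$ by Nguyen~\cite{Ng5} and for $t\le7$ by Huang and Zhou~\cite{HZ}. For $t\ge8$, the best bound we know of is that of~\cite{ZHZ}. We replace its exponent $O(\log\omega)$ by $(\log\omega)^{o(1)}$.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that every $P_t$-free graph $G$ with $\omega=\omega(G)\ge4$ satisfies
\[
\chi(G)\le\omega^{\,2^{C\sqrt{\log\log\omega}}}.
\]
In particular, $\chi(G)\le2^{(\log\omega)^{1+o(1)}}$.
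\end{theorem}

We first prove this bound for $\chi_f$, by an explicit recurrence, and then transfer it to $\chi$ by the following theorem.

\begin{theorem}\label{thm:round}
There is a constant $d$ such that $\chi(G)\le\chi_f(G)^d$ for every $P_t$-free graph $G$.
\end{theorem}

The main open question is whether $\chi$ is polynomial in $\omega$ for every $t$, and we do not settle it. Replacing vertices by stable sets preserves $P_t$-freeness. So Theorem~\ref{thm:round} shows that the question is equivalent to asking whether every $P_t$-free graph $G$ has a stable set of size $|V(G)|/\omega(G)^{O(1)}$. For $t=5$, Nguyen~\cite{NgF} proved this fractional statement before the integral one.

Besides classical facts, we use one external result, and only for Theorem~\ref{thm:round}. It is the Erd\H{o}s--Hajnal property of paths, due to Huang, Zhou, and Zhou~\cite[Theorem~1.1]{HZZ} and independently to Nguyen~\cite{NgEH}.

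\begin{theorem}[\cite{HZZ,NgEH}]\label{thm:EH}
There is $\xi>0$ such that every $P_t$-free graph on $n$ vertices has a clique or a stable set of size at least $n^{\xi}$.
\end{theorem}

\medskip
\noindent\textbf{Method.}
The argument of~\cite{ZHZ} spends a factor polynomial in $\omega$ to reduce the clique number by a constant factor, and does so about $\log\omega$ times. To avoid repeating this cost, we replace $\chi$ by an abstract submeasure and work at several scales.

Both theorems rest on Lemma~\ref{lem:loose}, which bounds the size of a set that has no two large, nearly complete subsets. Its proof uses the labelings and the decomposition of~\cite{ZHZ}. The new step is to group the vertices by a height of their lower neighborhoods, which removes the need to iterate.

For Theorem~\ref{thm:round}, we fix a fractional coloring of an extremal graph. An adaptation of a theorem of Huang and Zhou~\cite{HZ} yields, inside each large set, a stable set that sees many colors. Neighborhoods between two stable sets have bounded VC-dimension. Double sampling and chaining, in the manner of~\cite{HW,Du}, then give a few vertices whose common neighbors almost avoid those colors. Sets covered by small neighborhoods, which also play a central role in~\cite{Oum}, are handled by induction on the length of a path.

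For the fractional bound, a path argument improves the density between a few sets, so that such systems of sets can be nested. This argument and the resulting recursion on scales follow ideas of Nguyen, Scott, and Seymour~\cite{NSS}.

\section{The loose-set lemma}\label{sec:loose}
A \emph{submeasure} on $G$ is a monotone subadditive function $\nu\colon2^{V(G)}\to[0,\infty)$ with $\nu(\varnothing)=0$ and $\nu(A\cup B)=\max\{\nu(A),\nu(B)\}$ whenever $A$ and $B$ are anticomplete. The chromatic number is an example. We call $\nu(X)$ the \emph{mass} of $X$.

A \emph{labeling} of a set $X$ is a map $\ell\colon X\to\mathbb Z$, and its fibers are its \emph{classes}. The \emph{lower neighborhood} $N^-(u)$ consists of the neighbors of $u$ in $X$ with smaller label. A set is \emph{$x$-thin} for $\nu$ if it has an injective labeling in which all lower neighborhoods have mass at most $x$.

Let $\beta>0$ and let $L\ge4$ be an integer. A set $Z$ is \emph{$(\beta,L)$-loose} if, for all $x\ge\beta$ and all $A,B\subseteq Z$ of mass greater than $Lx$, some $v\in B$ has $\nu(A\setminus N(v))>x$. If a $\beta$-thin set is not $(\beta,L)$-loose, then there are $x\ge\beta$ and sets $A,B$ of mass greater than $(L-2)x$ with
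\begin{equation}\label{eq:oneway}
\nu(A\setminus N(v))\le x\quad(v\in B),\qquad \nu(B\cap N(u))\le x\quad(u\in A).
\end{equation}
To see this, take a violating pair $A,B$ and let $z$ be the last vertex of $B$. Delete from $A$ the vertices that do not come after $z$. They lie in $(A\setminus N(z))\cup N^-(z)$, so they have mass at most $2x$.

We say that $\nu$ is \emph{$(\beta,L)$-tame} if every singleton has mass at most $\beta$ and there are a family of \emph{tiny} sets, a monotone function $g\colon2^{V(G)}\to\{0,\dots,L-1\}$, and sets $C(Y)\subseteq V(G)$ such that the following hold for all $x\ge\beta$ and $Y\subseteq V(G)$.
\begin{enumerate}[label=(T\arabic*)]
\item A labeled set whose classes have mass at most $x$ and whose lower neighborhoods are tiny has mass at most $Lx$.
\item If $A\cap C(Y)=\varnothing$ and $\nu(A\setminus N(v))\le x$ for all $v\in Y$, then $\nu(A)\le Lx$.
\item If $u\in C(Y)$ and $H\subseteq C(Y)\cap N(u)$ is not tiny, then $g\bigl((Y\cap N(u))\cup H\bigr)>g(Y)$.
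\end{enumerate}
For the rest of the paper, $c=3^t\,t!$.

\begin{lemma}\label{lem:loose}
If $\nu$ is a $(\beta,L)$-tame submeasure on a $P_t$-free graph, then every $(\beta,L)$-loose set $Z$ has mass at most $L^c\beta$.
\end{lemma}
\begin{proof}
Call a labeling \emph{$k$-short} if there is no induced $P_k$ whose first vertex has a smaller label than all its other vertices. Let $a_2=L$ and $a_k=a_{k-1}^{3k}$. We show by induction on $k$ that, for $x\ge\beta$, a set $V\subseteq Z$ with a $k$-short labeling $\ell$ whose classes have mass at most $x$ satisfies $\nu(V)\le a_kx$. This suffices, since an injective labeling of $Z$ is $t$-short and $a_t\le L^c$.

For $k=2$ the classes are pairwise anticomplete. So let $k\ge3$ and $a=a_{k-1}$. For $X\subseteq V$, let $B_j(X)$ be the set of vertices of $N(X)\cap V$ from which there is no $P_j$ into $X$. A nonempty connected set $X\subseteq U$ is a \emph{$j$-module of $U$} if $N(X)\cap U\subseteq B_j(X)$. A $j$-module of a $j$-module of $U$ is a $j$-module of $U$, and a $j$-module is also a $(j+1)$-module.

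\smallskip
\emph{Claim 1. Let $U\subseteq V$ and $z\ge x$, and let $\mathcal X$ be a family of $j$-modules $X$ of $U$ with $\nu(N(X)\cap U)\le z$. Then there are pairwise anticomplete $j$-modules of $U$, each inside a member of $\mathcal X$, that cover $\bigcup\mathcal X$ except for a set of mass at most $x+az$.}

This is essentially \cite[Lemma~2.1]{ZHZ}. List the maximal members $X_1,X_2,\dots$ of $\mathcal X$ in nondecreasing order of their least labels $\ell_1,\ell_2,\dots$. Assign each $y\in\bigcup\mathcal X$ to the first $i$ with $y\in N[X_i]$. Among the vertices assigned to $i$, let $C_i$ be those in $X_i$ and let $E_i$ be the others. The sets $C_i$ are pairwise anticomplete, and we take their components.

Let $D$ be a component of $C_i$ and let $w\in N(D)\cap U$. If $w\notin X_i$, then $w\in B_j(D)$ because $X_i$ is a $j$-module. Otherwise $w\in N(X_h)$ for some $h<i$, and $X_h$ is anticomplete to $D$. Take a shortest path in $X_h\cup\{w\}$ from $X_h\setminus X_i$ to $w$. A $P_j$ from $w$ into $D$ would extend it to an induced path on more than $j$ vertices from $N(X_i)\cap U$ into $X_i$, which is impossible. So $D$ is a $j$-module of $U$.

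Each $y\in E_i$ lies in some $X_h$ with $h>i$, so $\ell(y)\ge\ell_h\ge\ell_i$. Let $E^=$ be the set of those $y$ with $\ell(y)=\ell_i$, and let $E^+$ be the rest of $\bigcup_iE_i$. If $y\in E_i\cap E^=$ and $y'\in E^=$ has a smaller label, then $y'\in X_{h'}$ for some $h'$ with $\ell_{h'}=\ell(y')<\ell_i$. Thus $h'<i$, and $y'$ is not adjacent to $y$. Hence $\nu(E^=)\le x$.

Give the vertices of $E^+\cap E_i$ the new label $i$. Suppose that $y_1\cdots y_{k-1}$ is an induced path in $E^+$ such that $y_1$ has new label $i$ and the other vertices have larger new labels. These other vertices lie outside $N[X_i]$, and all $k-1$ vertices have $\ell>\ell_i$. Prepending a shortest path in $X_i\cup\{y_1\}$ from a vertex of label $\ell_i$ to $y_1$ contradicts that $\ell$ is $k$-short. So the new labeling is $(k-1)$-short, and $\nu(E^+)\le az$. This proves Claim~1.

\smallskip
\emph{Claim 2. Let $z_j=a^{3(j-2)}x$ and $V'\subseteq V$. For $2\le j<k$, there are pairwise anticomplete $j$-modules $X$ of $V'$ with $\nu(B_j(X))\le z_j$ that cover $V'$ except for a set of mass at most $z_j$. For $j=k$, if $g(N^-(u))$ is constant over $u\in V'$, then $\nu(V')\le z_k$.}

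Here $N^-(u)$ is taken in $V$. We use induction on $j$. For $j=2$, take the components of $V'$. For $j\ge3$, put $z=z_{j-1}$. We build a rooted forest of connected sets whose roots are the components of $V'$. If $j<k$ and a node $U$ has $\nu(B_j(U))\le z_j$, we \emph{retain} it as a leaf. At any other node $U$, let $\mathcal X$ be the family of $(j-1)$-modules $X\ne U$ of $U$ with $\nu(N(X)\cap U)\le z$, and let $W=U\setminus\bigcup\mathcal X$. Then
\begin{equation}\label{eq:W}
\nu(W\setminus N(v))\le z\qquad\text{for all }v\in B_j(U).
\end{equation}
Indeed, apply the case $j-1$ to $U\setminus N(v)$, and let $X$ be one of the resulting sets. A $P_{j-1}$ from a vertex of $U\cap N(v)$ into $X$ would give a $P_j$ from $v$ into $U$. So $N(X)\cap U\subseteq B_{j-1}(X)$. Also $X\ne U$, since $v$ has a neighbor in $U$. Thus $X\in\mathcal X$, and \eqref{eq:W} follows.

We claim that $\nu(W)\le2Lz$. If $j<k$, this follows from \eqref{eq:W} and looseness, because $\nu(B_j(U))>Lz$. If $j=k$, take $y\in U$ with least label, and let $Y=N^-(y)$. Then $Y\subseteq B_k(U)$, so $\nu(W\setminus C(Y))\le Lz$ by (T2). For $u\in U\cap C(Y)$, let $H=N^-(u)\cap U\cap C(Y)$. We have $N^-(u)\supseteq(Y\cap N(u))\cup H$ and $g(N^-(u))=g(Y)$, so $H$ is tiny by (T3). Now (T1) gives $\nu(U\cap C(Y))\le Lx$, and the bound on $\nu(W)$ follows.

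Let the children of $U$ be the sets that Claim~1 gives for $\mathcal X$. The set $E_U$ of vertices of $U$ in no child has mass at most $2Lz+x+az\le a^2z$. Label each vertex of $E_U$ by the depth of $U$. Nodes of equal depth are anticomplete, so each class has mass at most $a^2z$. An induced path that starts in $E_U$ and continues at greater depth continues inside one child of $U$. That child is a $(k-1)$-module of $U$, so this labeling is $(k-1)$-short. Hence $\nu(\bigcup_UE_U)\le a^3z=z_j$. The remaining vertices lie in the retained nodes, which are pairwise anticomplete $j$-modules of $V'$. If $j=k$, no node is retained. This proves Claim~2.

Since $g$ takes at most $L$ values, $\nu(V)\le Lz_k\le a_kx$.
\end{proof}

\section{Anticomplete or dense sets}\label{sec:dich}
The next lemma is essentially \cite[Theorem~2.1]{HZ}, which concerns $\nu=\chi$. We need it for all submeasures, so we include a proof, following~\cite{HZ}.

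\begin{lemma}\label{lem:dich}
There is an integer $b\ge1$ with the following property. Let $\nu$ be a submeasure on a $P_t$-free graph and let $n\ge2$ be an integer. Suppose that $\nu(X)>0$ and $\nu(\{v\})\le n^{-b}\nu(X)$ for all $v\in X$. Then $X$ has disjoint subsets $X_1,\dots,X_n$ of mass at least $n^{-b}\nu(X)$ that are either pairwise anticomplete or satisfy $\nu(X_i\setminus N(v))\le n^{-4}\nu(X_i)$ for all $i<j$ and $v\in X_j$.
\end{lemma}
\begin{proof}
Assume that $\nu(X)=1$. By Theorem~\ref{thm:EH}, we can take for $M$ a fixed integer power of $n$ such that $M\ge8t$ and every $M$-vertex $P_t$-free graph has a clique or a stable set of size $2n$. Let $q=M^{-2t-10}$, $\lambda=M^2/q$, and $p=\lambda^{-3t}$, and define $b$ by $n^{-b}=M^{-6}p$. We use two facts about subsets of $X$.
\begin{enumerate}[label=(\roman*)]
\item If $y\ge p$, then a set of mass at least $2My$ has $M$ disjoint subsets of mass at least $y$.
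\item If $\nu(U\cap N[v])\le y$ for all $v\in U$, then $\nu(U)\le ty$.
\end{enumerate}
For (i), repeatedly remove a minimal set of mass at least $y$; it has mass at most $2y$. Fact (ii) is the Gy\'arf\'as path argument. If it fails, take a component $D_1$ of $U$ of largest mass and $v_1\in D_1$. Let $D_{i+1}$ be a component of $D_i\setminus N[v_i]$ of largest mass, and let $v_{i+1}\in D_i\cap N(v_i)$ have a neighbor in $D_{i+1}$. Then $v_1\cdots v_t$ is an induced path.

Call a vertex $v$ \emph{$e$-pure} to a set $B$ if it has no neighbor in $B$ or $\nu(B\setminus N(v))\le e$.

\smallskip
\emph{Step 1. There are disjoint $B_1,\dots,B_M\subseteq X$ of mass at least $p$ such that every vertex of $B_j$ is $q\nu(B_i)$-pure to $B_i$ for all $i<j$.}

Suppose not, and let $e_r=\lambda^{3r-6}p$. We prove the following by induction on $r\in\{2,\dots,t\}$. If $F,Y\subseteq X$ are disjoint and there is no $P_r$ from a vertex of $Y$ into $F$, then there is a sequence of disjoint subsets of $F$ such that
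\begin{itemize}
\item each has mass at least $e_r/q$, and the rest of $F$ has mass at most $\lambda^2e_r$;
\item to each of them, all vertices of $Y$ and of the later sets are $e_r$-pure.
\end{itemize}
We may assume that $\nu(F)>\lambda^2e_r$, since otherwise the empty sequence works. For $r=2$, take the single set $F$.

Let $r\ge3$, $e=e_{r-1}$, and $s=\lambda^2e$. Choose a longest sequence $F_1,\dots,F_f$ of disjoint subsets of $F$, each of mass at least $e/q$, in which vertices of later sets are $e$-pure to earlier sets and $\nu(F\setminus\bigcup_i F_i)\le3fs$. Then $1\le f<M$. Let
\[
U_i=\{v\in F_i:\nu(F_i\cap N[v])\le3s\},\qquad V_i=\{v\in F_i:\nu(F_i\setminus N(v))\le4s\}.
\]
By (ii), $\nu(U_i)\le3ts$. By (i) and our supposition, $\nu(V_i)<8Ms/q$.

Let $y\in Y$, $D=F_i\cap N(y)$, and $Z=F_i\setminus N(y)$, and suppose that $\nu(Z)\ge2s$. There is no $P_{r-1}$ from $D$ into $Z$, so induction gives subsets $S_1,\dots,S_h$ of $Z$ with $h\ge1$. If $\nu(D)\ge2s$, we could replace $F_i$ by $S_1,\dots,S_h,D$. If $\nu(D)<2s$ and $h\ge2$, we could replace it by $S_1,\dots,S_h$. Both contradict the choice of $f$. So $\nu(D)<2s$ and $h=1$, whence $\nu(F_i\setminus S_1)\le3s$. Every vertex of $D$ is $e$-pure to $S_1$, and therefore $D\subseteq U_i\cup V_i$.

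It follows that every $y\in Y$ is $2s$-pure to $F_i\setminus(U_i\cup V_i)$. Keep those of these sets that have mass at least $e_r/q$. The rest of $F$ has mass at most $M(3s+3ts+8Ms/q+e_r/q)\le\lambda^2e_r$. This completes the induction.

Now use (i) to find $M$ disjoint subsets $F$ of $X$ of mass at least $1/(2M)>\lambda^2e_t$. Apply the case $r=t$ to each, with $Y=X\setminus F$. The first sets of the $M$ resulting sequences contradict our supposition.

\smallskip
\emph{Step 2.}
For $v\in B_j$, let its \emph{type} $\tp(v)$ be the set of $i<j$ such that $v$ has a neighbor in $B_i$. For each $t$-set $I\subseteq\{1,\dots,M\}$, partition $B_j$ according to $\tp(v)\cap I$. Obtain $B_j'$ by deleting all parts, for all $I$, of mass at most $tq\nu(B_j)$. Since $(2M)^ttq\le1/2$, we have $\nu(B_j')\ge\nu(B_j)/2$.

For any choice of vertices $v_j\in B_j'$, the graph $J$ on $\{1,\dots,M\}$ with edges $ij$ for $i\in\tp(v_j)$ is $P_t$-free. Indeed, given a $t$-set $I$, go through $j\in I$ in decreasing order. Choose a vertex in the part of $B_j$ containing $v_j$ that is adjacent to all previously chosen vertices having a neighbor in $B_j$. The part has mass greater than $tq\nu(B_j)$, so this is possible. The chosen vertices induce $J[I]$.

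Call a union of type classes of $B_j'$ \emph{light} if it has mass at most $M^{-6}\nu(B_j)$. Some distribution on $B_j'$ gives every light set probability at most $M^{-4}$. Otherwise every nonempty collection of type classes has more than a fraction $M^{-4}$ of its members in one light set. As there are at most $2^M$ types, $M^5$ light sets would then cover $B_j'$, which is impossible. Choose the $v_j$ independently from these distributions.

For a $2n$-set $I$ and $j\in I$, let $Q_j^0(I)$ and $Q_j^1(I)$ be the sets of vertices of $B_j'$ whose types contain none, respectively all, of the elements of $I$ below $j$. If $n$ of the sets $Q_j^\eta(I)$ are light, then the probability that $v_j\in Q_j^\eta(I)$ for all $j\in I$ is at most $M^{-4n}$. There are at most $2M^{2n}$ pairs $(I,\eta)$, so some outcome avoids all these events. For this outcome, let $I$ be a stable set ($\eta=0$) or a clique ($\eta=1$) of $J$ of size $2n$. At least $n$ of the sets $Q_j^\eta(I)$ are not light. They are as required, since $qM^6\le n^{-4}$.
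\end{proof}

\section{The token lemma}\label{sec:token}
Let $\sigma=2c(3b+6)$ and $\tau=4\sigma$. In this section $n_0$ and $D$ are sufficiently large in terms of $t$. Let $G$ be a $P_t$-free graph with $k=\chi_f(G)$, and let $\nu$ be a submeasure that is \emph{$D$-extremal}, meaning that
\[
\nu(V(G))=1\qquad\text{and}\qquad\nu(X)\le(\chi_f(X)/k)^D\quad\text{for all }X\subseteq V(G).
\]
Represent a fractional coloring by sets $\Omega_v\subseteq[0,1]$ of \emph{colors}, of Lebesgue measure $\vol(\Omega_v)=1/k$, that are disjoint for adjacent vertices. All sets of colors below are measurable. Each set $I_\theta=\{v:\theta\in\Omega_v\}$ is stable. For a set $F$ of colors and $a>0$, extremality gives
\begin{equation}\label{eq:palette}
\nu\bigl(\{v:\vol(\Omega_v\cap F)\ge a/k\}\bigr)\le(\vol(F)/a)^D,
\end{equation}
because the sets $I_\theta$ with $\theta\in F$ form a fractional coloring of this set with weight $k\vol(F)/a$.

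We also use the following fact.
\begin{equation}\label{eq:VC}
\text{If $I,S$ are stable, $|S|\le m$, and $m\ge2$, then $|\{N(u)\cap S:u\in I\}|\le m^t$.}
\end{equation}
Otherwise the Sauer--Shelah lemma~\cite{Sa} gives $s_1,\dots,s_t\in S$ on which $I$ realizes every neighborhood. Taking $u_i\in I$ adjacent to exactly $s_i$ and $s_{i+1}$ among them, we get an induced path $s_1u_1s_2\cdots s_t$.

\begin{lemma}\label{lem:net}
Let $m\ge n_0$, and let $v_1,\dots,v_m$ be independent random vertices that always form a stable set, with repetitions allowed. Suppose that, for each $u\in W$, the expected number of $j$ with $v_j\in N(u)$ is at least $m^{1/4}$. Then, for some outcome, the vertices $u\in W$ for which there is no such $j$ form a set of mass at most $m^{-D}$. The same holds with $v_j\notin N(u)$ in place of $v_j\in N(u)$.
\end{lemma}
\begin{proof}
The two versions have the same proof. Say that $u\in W$ \emph{fails} if there is no such $j$. Fix a color $\theta$, and let $v_1',\dots,v_m'$ be an independent copy of the sequence. If some $u\in W\cap I_\theta$ fails, then by Chebyshev's inequality, with conditional probability at least $1/2$ it has at least $m^{1/4}/2$ neighbors in the second sequence. By \eqref{eq:VC}, the vertices of $I_\theta$ have at most $m^{2t}$ adjacency patterns to the two sequences. Exchanging each $v_j$ with $v_j'$ independently with probability $1/2$ preserves the distribution. So the probability that some vertex of $W\cap I_\theta$ fails is at most $2m^{2t}2^{-m^{1/4}/2}\le1/m$. Hence, for some outcome, the colors of the failing vertices have total measure at most $1/m$. Now apply \eqref{eq:palette} with $a=1$.
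\end{proof}

Let $R$ be a set of vertices and $F$ a set of colors. A common neighbor $u$ of $R$ is \emph{exceptional} if $\vol(\Omega_u\cap F)\ge1/(8nk)$. The pair $(R,F)$ is an \emph{$n$-token} if $|R|\le n^4$, $\vol(F)\ge1/(2n)$, and the exceptional vertices form a set of mass at most $n^{-3\tau}$.

\begin{lemma}\label{lem:token}
Let $n\ge n_0$, let $S$ be stable, and let $F\subseteq\bigcup_{v\in S}\Omega_v$ with $\vol(F)\ge1/(2n)$. Then $(R,F)$ is an $n$-token for some $R\subseteq S$.
\end{lemma}
\begin{proof}
For $\theta\in F$, let $v_\theta$ be the first vertex of $S\cap I_\theta$ in some fixed order. For each vertex $u$, let $M(u)=\{\theta\in F:v_\theta\notin N(u)\}$, so that $\Omega_u\cap F\subseteq M(u)$. Let $\delta_i=n^{-3}4^{-i}$. Apply Lemma~\ref{lem:net} to $n^4$ samples $v_\theta$ with $\theta$ uniform in $F$. We get $R\subseteq S$ whose common neighbors satisfy $\vol(M(u))\le\delta_0$, except for a set of mass at most $n^{-4D}$. It remains to bound the mass of
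\[
W=\{u:\vol(M(u))\le\delta_0\text{ and }\vol(\Omega_u\cap F)\ge1/(8nk)\}.
\]

Define the distance between $u$ and $u'$ to be $\vol(M(u)\mathbin{\triangle}M(u'))$. For $\delta\le\delta_0$, a stable set has at most $\delta^{-3t}$ vertices at pairwise distance greater than $\delta$. Indeed, $\lceil\delta^{-2}\rceil$ random vertices $v_\theta$ would distinguish $\lfloor\delta^{-3t}\rfloor+1$ such vertices with positive probability, contrary to \eqref{eq:VC}.

Call $u$ \emph{$i$-rich} if the colors of the vertices within distance $\delta_i$ of $u$ have total measure at least $\delta_i$. Every vertex is $i$-rich once $\delta_i\le1/k$. Consider $i$-rich vertices at pairwise distance greater than $3\delta_i$. By the previous paragraph, each color is counted for at most $\delta_i^{-3t}$ of them, so there are at most $\delta_i^{-3t-1}$ of them. Hence every set of $i$-rich vertices is covered by at most $\delta_i^{-3t-1}$ balls of radius $3\delta_i$ centered in that set.

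In particular, the vertices that are $(i+1)$-rich but not $i$-rich are covered by at most $\delta_{i+1}^{-3t-1}$ balls of radius $\delta_i$ centered at such vertices. Each of these balls has mass at most $\delta_i^D$ by \eqref{eq:palette}.

Now let $u\in W$ be $i$-rich for all $i\ge0$. Put $M_0(u)=\varnothing$. For $i\ge1$, fix a cover of the $i$-rich vertices as above, and let $M_i(u)=M(u')$, where $u'$ is a center within distance $3\delta_i$ of $u$. The sets $F_i(u)=M_{i+1}(u)\setminus M_i(u)$ cover $M(u)$ up to a null set, and $\vol(F_i(u))\le4\delta_i$. So for some $i$ we have $\vol(\Omega_u\cap F_i(u))\ge2^{-i-1}/(8nk)$. There are at most $\delta_{i+1}^{-6t-2}$ possibilities for $F_i(u)$. By \eqref{eq:palette}, each accounts for a set of mass at most $(64n2^i\delta_i)^D\le\delta_i^{D/2}$. Altogether, the exceptional vertices have mass at most
\[
n^{-4D}+\sum_{i\ge0}\bigl(\delta_{i+1}^{-3t-1}\delta_i^{D}+\delta_{i+1}^{-6t-2}\delta_i^{D/2}\bigr)\le n^{-3\tau}.\qedhere
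\]
\end{proof}

Let $g_n(Y)$ be the maximum number of $n$-tokens $(R,F)$ with $R\subseteq Y$ and with pairwise disjoint sets $F$. Then $g_n$ is monotone and $g_n\le2n$. For each $Y$, fix such a maximum family and let $R_n(Y)$ be the union of its sets $R$, so that $|R_n(Y)|\le2n^5$. Let $C_n(Y)$ be the set of common neighbors of $R_n(Y)$ that are exceptional for none of these tokens. The other common neighbors have mass at most $n^{-2\tau}$.

\begin{lemma}\label{lem:three}
Let $n\ge n_0$ be an integer and let $\nu(X)\ge n^{-\tau}$.
\begin{enumerate}[label=(\alph*)]
\item If $\nu(\{v\})\le n^{-3b}\nu(X)$ for all $v\in X$, then $X$ has $n^3$ pairwise anticomplete subsets of mass at least $n^{-3b}\nu(X)$.
\item If $F$ is a set of colors, $a>0$, and $\vol(\Omega_v\cap F)\ge a/k$ for all $v\in X$, then some stable set $S\subseteq X$ has $\vol\bigl(F\cap\bigcup_{v\in S}\Omega_v\bigr)\ge a/n$.
\item If $X\subseteq C_n(Y)$, then $g_n(R_n(Y)\cup X)>g_n(Y)$.
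\end{enumerate}
\end{lemma}
\begin{proof}
For $n\ge k$, a single vertex proves (b). So the three implications below prove the lemma by downward induction on $n$.

\emph{(b) for $n$ implies (c) for $n$.} Each vertex of $X$ has at least half of its colors outside those of the tokens fixed for $Y$. By (b) and Lemma~\ref{lem:token}, there is another token with its vertices in $X$ and with colors disjoint from theirs.

\emph{(c) for $n^2$ implies (a) for $n$.} Apply Lemma~\ref{lem:dich} with $n^3$, and suppose that its second outcome holds. Let $Y_i=\bigcup_{j>i}X_j$. The nonneighbors in $X_i$ of the at most $2n^{10}$ vertices of $R_{n^2}(Y_i)$ have mass at most $\nu(X_i)/2$. Since $\nu(X_i)\ge n^{-\tau-3b}\ge4n^{-2\tau}$, the set $X_i\cap C_{n^2}(Y_i)$ has mass at least $n^{-2\tau}$. Hence $g_{n^2}(Y_{i-1})>g_{n^2}(Y_i)$ for $1\le i\le n^3$. This contradicts $g_{n^2}\le2n^2$.

\emph{For $n<k$, (a) for $n$ and (b) for $n^2$ imply (b) for $n$.} Singletons have mass at most $k^{-D}<n^{-D}$, so (a) applies. We go through the resulting anticomplete sets and add to $S$ a stable subset of each. Let $F_0$ be the set of colors of $F$ seen so far, and suppose that $\vol(F_0)<a/n$. By \eqref{eq:palette}, the vertices with $\vol(\Omega_v\cap F_0)\ge a/(2k)$ have mass at most $(2/n)^D$. After deleting them, the next set still has mass at least $n^{-2\tau}$. Applied with $F\setminus F_0$ and $a/2$, statement (b) for $n^2$ gives a stable subset seeing new colors of measure at least $a/(2n^2)$. We are done after at most $2n$ steps.
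\end{proof}

\begin{lemma}\label{lem:thinloose}
Let $n\ge n_0$ be an integer, $\beta=n^{-\sigma}$, and $L=n^{3b+6}$. If all singletons have mass at most $\beta$, then every $\beta$-thin set is $(\beta,L)$-loose.
\end{lemma}
\begin{proof}
Otherwise take $x,A,B$ as in \eqref{eq:oneway}, and let $m=n^3$. By Lemma~\ref{lem:three}(a), $A$ has pairwise anticomplete subsets $A_1,\dots,A_m$ of mass greater than $(m+1)x$, and $B$ has such subsets $B_1,\dots,B_m$. By the minimax theorem, each pair $(i,j)$ satisfies one of the following:
\begin{itemize}
\item some random vertex of $B_j$ is nonadjacent to each $u\in A_i$ with probability at least $1/2$;
\item some random vertex of $A_i$ is adjacent to each $v\in B_j$ with probability at least $1/2$.
\end{itemize}
So either some $i$ satisfies the first for $m/2$ values of $j$, or some $j$ satisfies the second for $m/2$ values of $i$. In the former case, apply Lemma~\ref{lem:net} with one random vertex from each $B_j$. It covers $A_i$ by $m$ sets $A\setminus N(v)$ with $v\in B$ and a set of mass at most $m^{-D}\le x$. In the latter case, it covers $B_j$ by $m$ sets $B\cap N(u)$ with $u\in A$ and a set of mass at most $x$. Both contradict \eqref{eq:oneway}.
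\end{proof}

\section{Proof of the rounding theorem}\label{sec:round}
Given a submeasure $\mu$, let $\mu^*(X)$ be the least $x\ge0$ such that $X$ is the union of a set $X_0$ with $\mu(X_0)\le x$ and at most $x$ sets that are $x$-thin for $\mu$. Thin subsets of anticomplete sets can be merged in pairs, so $\mu^*$ is a submeasure. We have $\mu^*\le\mu$, with equality whenever $\mu^*<1$, and $\mu^*\le1$ on singletons. Furthermore,
\begin{equation}\label{eq:tower}
\begin{gathered}
\text{if a labeled set $Z$ has $\mu^*\le x$ on its classes and $\mu\le1$ on its lower}\\
\text{neighborhoods, then $\mu^*(Z)\le x+1$.}
\end{gathered}
\end{equation}
Indeed, the union of the $i$th thin sets of all the classes is $(x+1)$-thin, and so is the union of their sets $X_0$.

Given sets $S_v\subseteq V(G)$ for $v\in V(G)$, call an induced path $v_1\cdots v_r$ \emph{free} if $v_j\notin S_{v_i}$ for all $i<j$.

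\begin{proposition}\label{prop:rank}
For each $r\ge1$ there are $K_r,D_r\ge1$ with the following property. Let $\mu$ be a submeasure on a $P_t$-free graph $G$ and let $\kappa>0$. Suppose that $\mu(X)\le(\chi_f(X)/\kappa)^{D_r}$ whenever $\chi_f(X)\le\kappa$, and that there are sets $S_v$ with $\mu(S_v)\le1$ for which $G$ has no free $P_r$. Then $\mu^*(V(G))\le K_r(\chi_f(G)/\kappa)^{D_r}$.
\end{proposition}
\begin{proof}
For $r=1$ the graph is empty. Let $r\ge2$. Choose an integer $n_1\ge n_0$ with $n_1^{\sigma/4}\ge4K_{r-1}$, and let $K_r=n_1^\sigma$. Choose $D=D_r\ge16D_{r-1}$ large enough for Section~\ref{sec:token} and with $(1-1/(4n_1))^D\le n_1^{-\sigma}$.

Suppose that the conclusion fails. Passing to a nonempty subset $X$ that maximizes $\mu^*(X)/\chi_f(X)^D$, we may assume that $V(G)$ is such a maximizer. Let $T=\mu^*(V(G))$ and $k=\chi_f(G)$. Since $\mu^*\le\mu$, the hypothesis forces $k>\kappa$, and so $T>K_r$. The submeasure $\nu=\mu^*/T$ is $D$-extremal, and singletons and the sets $S_v$ have mass at most $1/T$.

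We prove the following by downward induction on the integers $n\ge n_1$ with $n^{-\sigma}\ge1/T$. For $\beta=n^{-\sigma}$ and $L=n^{3b+6}$, \emph{the submeasure $\nu$ is $(\beta,L)$-tame, and every $\beta$-thin set has mass at most $\sqrt\beta$}. Since $L^c\beta=\sqrt\beta$, the second assertion follows from the first by Lemmas~\ref{lem:thinloose} and~\ref{lem:loose}.

Let $\gamma=\beta^4=n^{-\tau}$, and call a set tiny if it has mass at most $\gamma$. With $g=g_n$ and $C=C_n$, condition (T2) holds because $2n^5+1\le L$, and (T3) follows from Lemma~\ref{lem:three}(c). For (T1), let $Z$ be a labeled set with classes of mass at most $x\ge\beta$ and tiny lower neighborhoods. If $\gamma T<1$, these neighborhoods have $\mu<1$, and \eqref{eq:tower} gives $\nu(Z)\le x+\beta$. So assume that $\gamma T\ge1$.

Call $y\in Z$ \emph{covered} if it has a neighbor $u(y)\in Z$ with larger label such that $y\notin S_{u(y)}$. Among the uncovered vertices, the lower neighborhood of each $u$ lies in $S_u$. By \eqref{eq:tower}, they have mass at most $x+\beta$.

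Let $Q$ be the set of covered vertices in one class. For $y\in Q$, put
\[
S_y'=Q\cap\bigl(S_y\cup S_{u(y)}\cup N^-(u(y))\bigr),
\]
a set of mass at most $3\gamma$. If $y_1\cdots y_{r-1}$ were a free path in $Q$ for the sets $S_y'$, then $u(y_1)y_1\cdots y_{r-1}$ would be a free $P_r$ for the sets $S_v$. So the case $r-1$ applies to $G[Q]$, with the submeasure $\mu'=\nu/(3\gamma)$ and with $k\gamma^{1/D}$ in place of $\kappa$. Its first hypothesis holds by extremality. It gives
\[
(\mu')^*(Q)\le K_{r-1}\gamma^{-1/16}\le q,\qquad\text{where }q=\tfrac14\beta^{-1/2}\ge1.
\]
Thus $Q$ is the union of at most $2q$ sets that are $3q\gamma$-thin for $\nu$. Combining these over all classes, we write the set of covered vertices as a union of at most $2q$ sets that are $(3q+1)\gamma$-thin, and hence $\beta^3$-thin. By the induction hypothesis for $n^3$, the covered vertices have mass at most $2q\beta^{3/2}\le\beta$. So $\nu(Z)\le3x$, and the induction is complete.

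Finally, take $n=n_1$. We show that $V(G)$ is $(\beta,L)$-loose. Suppose that $x\ge\beta$, $\nu(B)>Lx$, and $\nu(A\setminus N(v))\le x$ for all $v\in B$. Lemmas~\ref{lem:three}(b) and~\ref{lem:token} give an $n$-token $(R,F)$ with $R\subseteq B$. By \eqref{eq:palette} applied to $[0,1]\setminus F$, the common neighbors of $R$ that are not exceptional have mass at most
\[
\Bigl(\frac{1-1/(2n)}{1-1/(8n)}\Bigr)^D\le\Bigl(1-\frac1{4n}\Bigr)^D\le\beta.
\]
Hence $\nu(A)\le(n^4+2)x\le Lx$, as required. Now Lemma~\ref{lem:loose} gives $1=\nu(V(G))\le\sqrt\beta$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
Let $\mu=(|V(G)|+1)\chi$. For $x\le|V(G)|$, only the empty set has $\mu\le x$, and the $x$-thin sets are the stable sets. So $\mu^*=\chi$. Proposition~\ref{prop:rank} with $r=t$, $\kappa=1/2$, and $S_v=\varnothing$ gives $\chi(G)\le K_t(2\chi_f(G))^{D_t}$. Since $\chi_f(G)\ge2$ unless $G$ is edgeless, the theorem follows.
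\end{proof}

\section{A recurrence for the fractional bound}\label{sec:rec}
Call a submeasure $\mu$ \emph{fractional} if, whenever $\mu(X)>Lx$ with $L\ge1$ and $x>0$, some probability distribution on $X$ gives every set $Y$ with $\mu(Y)\le x$ probability less than $1/L$. This property is preserved by scaling and by passing to induced subgraphs.

Let $\mu^\circ(X)$ be the least $x\ge0$ such that, for every nonnegative weighting $\rho$, some $A\subseteq X$ that is $x$-thin for $\mu$ has $\rho(X)\le x\rho(A)$. As in Section~\ref{sec:round}, $\mu^\circ$ is a submeasure. It equals $1$ on singletons, and $\mu^\circ\le\max\{1,\mu\}$. A labeled set with $\mu^\circ\le x$ on its classes and $\mu\le y$ on its lower neighborhoods has $\mu^\circ\le x+y$.

Moreover, $\mu^\circ$ is fractional. Indeed, if $\mu^\circ(X)>Lx$, then some distribution on $X$ gives every $Lx$-thin set probability less than $1/(Lx)$. It therefore gives every $Y$ with $\mu^\circ(Y)\le x$ probability less than $1/L$.

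For distributions $\rho,\rho'$, let $\overline e(\rho,\rho')$ be the probability that independent samples from them are equal or nonadjacent. We extend this bilinearly to weightings. A distribution $\rho$ is \emph{$m$-dense} for $\mu$ if $\overline e(\rho,\rho)\le1/m$ and $\rho(Y)\le1/m$ whenever $\mu(Y)\le1$. Let $\Phi(m)$ be the supremum of $\mu^\circ(V(G))$ over all $P_t$-free graphs $G$ and all fractional submeasures $\mu$ with no $m$-dense distribution.

\begin{proposition}\label{prop:rec}
For every integer $M\ge2$, the number $\Phi(M)$ is finite. If $n\ge64$ and $s\ge1$ are integers and $m=n^3$, then
\[
\frac{\log\Phi(m^s)}{\log m^s}\le8t\,\frac{\log\Phi(m)}{\log m}+20cts^2.
\]
\end{proposition}

For the next three lemmas, fix an integer $M\ge2$ and a fractional submeasure $\mu$ on a $P_t$-free graph $G$ with no $M$-dense distribution. Mass refers to $\nu=\mu^\circ$.

\begin{lemma}\label{lem:frac}
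Let $\beta\ge1$ and let $L\ge128M^2$ be an integer. Every set that is $(\beta,L)$-loose or $\beta$-thin for $\nu$ has mass at most $L^c\beta$.
\end{lemma}
\begin{proof}
A $\beta$-thin set is $(\beta,L)$-loose. Otherwise take $x,A,B$ as in \eqref{eq:oneway}. Choose distributions on $A$ and $B$ that give sets of mass at most $x$ probability less than $1/3$. Samples from them would be adjacent with probability both greater than $2/3$ and less than $1/3$.

By Lemma~\ref{lem:loose}, it remains to check that $\nu$ is $(\beta,L)$-tame. Let $\eps=1/(16M)$, and call $H$ tiny if $\mu(H)\le16M$. Then (T1) holds, as $x+16M\le Lx$. Let $g(Y)$ be the largest $j\le8M$ for which there are nonnegative weightings $\rho_1,\dots,\rho_j$ of $Y$ such that
\begin{itemize}
\item each has total weight in $[1-j\eps,1]$ and gives weight at most $\eps$ to every set with $\mu\le1$;
\item $\overline e(\rho_i,\rho_{i'})\le\eps$ for all $i\ne i'$.
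\end{itemize}
If $j=8M$, their normalized sum $\rho$ has $\overline e(\rho,\rho)\le4/j+4\eps\le1/M$ and is $M$-dense. So $g(Y)<8M$.

Fix such weightings with $j=g(Y)$, and let $C(Y)$ be the set of vertices $u$ with $\rho_i(Y\setminus N(u))\le\eps$ for all $i$. For (T3), restrict each $\rho_i$ to $N(u)$ and add a distribution on $H$, using that $\mu$ is fractional. For (T2), suppose that $\nu(A)>Lx$. Take a distribution $\pi$ on $A$ that gives sets of mass at most $x$ probability less than $1/L$. Then $\eps<\overline e(\pi,\sum_i\rho_i)\le8M/L\le\eps$, a contradiction.
\end{proof}

An \emph{$(n,\eps,x)$-system} in $X$ consists of $n$ distributions on $X$ such that any two have $\overline e\le\eps$, and each gives probability at most $\eps$ to every set of mass at most $x$.

\begin{lemma}\label{lem:nest}
Let $n^K\ge2M$, $\eps=(2n^K)^{-2K-1}$, and $h\ge1$. Suppose that, for all $x\ge1$, every set of mass greater than $hx$ has an $(n,\eps,x)$-system. Then $\nu(V(G))\le h^K$.
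\end{lemma}
\begin{proof}
Suppose not, and let $Q=n^K$. For $i=1,\dots,K$ we construct $n^i$ distributions such that any two have $\overline e\le(2Q)^{2i}\eps$, and each gives probability at most $\eps$ to every set of mass at most $h^{K-i}$. For $i=1$, use the hypothesis.

To pass from $i$ to $i+1$, replace the distributions one at a time. When replacing $\rho$, let $X$ be the set of vertices $u$ with $\rho'(V(G)\setminus N(u))\le2Q\,\overline e(\rho,\rho')$ for every other current distribution $\rho'$. By Markov's inequality, $\rho(X)\ge1/2$, so $\nu(X)>h^{K-i}$. Replace $\rho$ by an $(n,\eps,h^{K-i-1})$-system in $X$. In one round, the bound on $\overline e$ for a pair is multiplied by $2Q$ at most twice.

The average $\rho$ of the final $Q$ distributions has $\overline e(\rho,\rho)\le1/Q+1/(2Q)\le1/M$. Every set with $\mu\le1$ has mass at most $1$, and so has probability at most $\eps$. Thus $\rho$ is $M$-dense for $\mu$, a contradiction.
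\end{proof}

\begin{lemma}\label{lem:brush}
Let $m=n^3$ with $n\ge64$, and suppose that $\Delta=\Phi(m)^2(128M^2)^c$ is finite. If $0<\eps<1$, $x\ge1$, and $\nu(X)>(2\Delta/\eps)^tx$, then $X$ has an $(n,\eps,x)$-system.
\end{lemma}
\begin{proof}
First, every set $F$ of mass greater than $\Delta y$, with $y\ge1$, has a distribution that is $m$-dense for $\nu/y$. Otherwise, by the definition of $\Phi(m)$, every distribution on $F$ gives probability at least $1/\Phi(m)$ to some set that is $\Phi(m)y$-thin for $\nu$. Such a set has mass at most $\Delta y/\Phi(m)$ by Lemma~\ref{lem:frac}. This contradicts that $\nu$ is fractional.

Let $\eta=2/\sqrt m$ and $x_j=(2\Delta/\eps)^{j-2}x$. Call a distribution $\rho$ on $X$ \emph{$j$-good} if every $Y\subseteq X$ with $\rho(Y)\ge1/2$ has a subset $F$ of mass greater than $x_j$ such that
\begin{itemize}
\item $\rho(X\setminus N(u))\le\eta^2$ for all $u\in F$;
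\item the vertices from which there is a $P_j$ into $F$ have total probability at most $\eta$.
\end{itemize}
A distribution that is $m$-dense for $\nu/x_t$ is $t$-good. Indeed, the vertices of $Y$ that satisfy the first condition have probability at least $1/4$ by Markov's inequality, and there is no $P_t$. No distribution is $2$-good. So we may choose $j\ge3$ least such that there is a $j$-good distribution $\rho$.

Let $\rho(Y)\ge1/2$. We claim that there are $H,Y'\subseteq Y$ with $\rho(Y\setminus Y')\le2\eta$ and
\begin{equation}\label{eq:pure}
\nu(H)>2x_{j-1}/\eps,\qquad\nu(H\setminus N(v))\le2x_{j-1}\quad(v\in Y').
\end{equation}
Take $F\subseteq Y$ as in the definition. Let $y=x_j/\Delta=2x_{j-1}/\eps$, and let $\rho'$ be a distribution on $F$ that is $m$-dense for $\nu/y$. Let $Y'$ be the set of $v\in Y$ such that there is no $P_j$ from $v$ into $F$ and $\rho'(F\setminus N(v))\le\eta$. Since $\overline e(\rho,\rho')\le\eta^2$, we have $\rho(Y\setminus Y')\le2\eta$.

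For $Z\subseteq X$ with $\rho'(Z)\ge1/2$, let $H_Z=\{u\in Z\cap F:\rho'(F\setminus N(u))\le\eta^2\}$. Then $\rho'(H_Z)\ge1/4$, so $\nu(H_Z)>y$. Suppose that no $H_Z$ satisfies \eqref{eq:pure}. Then for each $Z$ there is $v\in Y'$ such that $F'=H_Z\setminus N[v]$ has mass greater than $2x_{j-1}-1\ge x_{j-1}$. There is no $P_{j-1}$ from a vertex of $F\cap N(v)$ into $F'$, since we could prepend $v$. As $\rho'(F\cap N(v))\ge1-\eta$, this shows that $\rho'$ is $(j-1)$-good. This contradiction proves the claim.

Apply the claim $n$ times, starting with $Y=X$ and replacing $Y$ by $Y'$ each time. This is possible because $2\eta n\le1/2$. On each resulting set $H$, choose a distribution that gives sets of mass at most $2x_{j-1}$ probability less than $\eps$. By \eqref{eq:pure}, these distributions form an $(n,\eps,x)$-system.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rec}]
Choose $K$ with $2^K\ge2M$, let $\eps$ be as in Lemma~\ref{lem:nest} for $n=2$, and let $L=\max\{128M^2,1/\eps\}$. By Lemma~\ref{lem:frac}, a set of mass greater than $L^cx$, with $x\ge1$, is not $(x,L)$-loose. Since $\nu$ is fractional, the two sets of a violating pair carry a $(2,\eps,x)$-system. So $\Phi(M)\le L^{cK}$ by Lemma~\ref{lem:nest}.

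Now let $m=n^3$, $M=m^s$, $K=3s+1\le4s$, and $\eps=(2n^K)^{-2K-1}$. Then $1/\eps\le M^{15s}$ and $2\Delta\le\Phi(m)^2M^{3c}$. Lemmas~\ref{lem:brush} and~\ref{lem:nest} give
\[
\Phi(M)\le(2\Delta/\eps)^{tK}\le\bigl(\Phi(m)^2M^{3c+15s}\bigr)^{4ts}.
\]
Taking logarithms and dividing by $\log M=s\log m$ gives the recurrence.
\end{proof}

\section{Solving the recurrence}\label{sec:analysis}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu(X)=|V(G)|+1$ for every nonempty $X$. This is a fractional submeasure. For $x\le|V(G)|$, its $x$-thin sets are the stable sets, so $\mu^\circ(V(G))=\chi_f(G)$. By the Motzkin--Straus theorem~\cite{MS}, every distribution $\rho$ on $V(G)$ has $\overline e(\rho,\rho)\ge1/\omega$. Hence $\chi_f(G)\le\Phi(m)$ for every $m>\omega$.

Let $i=\lceil\sqrt{\log\log\omega}\,\rceil$, $s=2^i$, and $m_j=2^{18s^j}$. Put $E_j=\log\Phi(m_j)/\log m_j$. Then $E_0$ depends only on $t$, and Proposition~\ref{prop:rec} gives $E_{j+1}\le8tE_j+20cts^2$. Thus
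\[
E_i\le(9t)^i(E_0+20ct\,4^i).
\]
Since $(i-1)^2\le\log\log\omega\le i^2$, we have $\log\omega<\log m_i\le18\cdot4^i\log\omega$. Therefore
\[
\log\chi_f(G)\le E_i\log m_i\le2^{O(i)}\log\omega.
\]
Theorem~\ref{thm:round} now completes the proof.
\end{proof}

\section*{Statement of AI use}
This paper was produced by Claude, an AI system made by Anthropic. The proofs have not been refereed or formally verified.

\end{document}
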